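\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,parskip}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definitionN}{Definition}

\title{Volume from finitely many approximate lengths\\ in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How accurately do the lengths of closed geodesics determine the volume of a closed negatively curved manifold? We show that if the marked lengths of two metrics agree up to a factor $1\pm\eps$ on the geodesics of length at most $L$, then the volumes agree up to a power of $\eps+e^{-L}$. This holds in every dimension and for any ratio of the curvature bounds. The main estimate uses no recurrence. It therefore also shows that a M\"obius map between the boundaries of two negatively curved Hadamard manifolds of bounded geometry induces a smooth conjugacy of their geodesic flows, even when there is no group action.
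\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of negative sectional curvature. Each non-trivial free homotopy class $c$ contains a unique closed geodesic, and the function $c\mapsto \ell_g(c)$ recording its length is the \emph{marked length spectrum}. Burns and Katok conjectured that this function determines the metric \cite{BK}, and Otal and Croke proved this for surfaces \cite{Otal,Croke}. A measurement gives only finitely many lengths, each with some error, so one would like to know how much geometry survives in data of the following kind.

\begin{definitionN}
Let $F:(M,g)\to(M',g')$ be a homotopy equivalence between closed negatively curved manifolds, let $\eps\ge0$ and let $0<L\le\infty$. The metrics have \emph{$(\eps,L)$-matching lengths} if
\[ |\ell_{g'}(F_*c)-\ell_g(c)|\le \eps\,\ell_g(c)\qquad\text{whenever } \ell_g(c)\le L.\]
\end{definitionN}

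We study the \emph{volume stability problem}: do such data determine the volume up to a small and controlled error? For surfaces and $L=\infty$, a sharp answer follows from the theorem of Croke and Dairbekov that longer marked lengths force larger area \cite{CD}. In higher dimensions, Hamenst\"adt showed that equal marked length spectra give equal volumes when one of the geodesic flows has a $C^1$ Anosov splitting \cite[Theorem A]{Ham99}. Butt obtained a quantitative version, assuming that one splitting is $C^{1+\alpha}$ \cite[Theorem 1.4]{Butt1}. She also showed that short geodesics approximately control the whole marked length spectrum \cite{Butt2}; see also Cantrell and Reyes \cite{CR}. For metrics close to a given one there are the local results of Guillarmou and Lefeuvre \cite{GL}. The splitting is $C^1$ under strict quarter pinching, but in general it is only H\"older continuous. Our purpose is to solve the volume stability problem with no assumption on the splitting and with no closeness of the metrics.

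Given a sequence $\mathbf K=(K_0,K_1,\dots)$ of numbers at least $1$, call $(M',g',F)$ \emph{$\mathbf K$-bounded} if the following hold:
\begin{itemize}
\item the curvatures of $g'$ lie in $[-K_0,-1/K_0]$, and $|\nabla^jR_{g'}|\le K_j$ for $j\ge1$;
\item $F$ is $K_0$-Lipschitz and lifts to a $(K_0,K_0)$-quasi-isometry of the universal covers.
\end{itemize}
Every smooth negatively curved $g'$ and every smooth $F$ satisfy this for some $\mathbf K$.

\begin{theoremA}\label{thm:A}
Let $(M,g)$ be a closed negatively curved smooth manifold and fix $\mathbf K$. There are $C,\beta>0$ such that for every $\mathbf K$-bounded $(M',g',F)$ with $(\eps,L)$-matching lengths,
\[ \left|\frac{\vol(M',g')}{\vol(M,g)}-1\right|\le C\,(\eps+e^{-L})^{\beta}.\]
\end{theoremA}

Compactness enters only when we turn lengths into local data and when we add up local volumes. The estimate between these two steps needs no periodic orbits, invariant measures or recurrence, and this gives a second result. For a Hadamard manifold $Y$ of curvature at most $-1$, the substitute for the marked length spectrum is the cross ratio of the visual metrics on $\partial Y$. A homeomorphism of boundaries preserving the cross ratio is called \emph{M\"obius}. Biswas showed that a M\"obius map extends to a $(1,\log 2)$-quasi-isometry and induces a topological conjugacy of the geodesic flows \cite{Biswas}.

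\begin{theoremA}\label{thm:B}
Let $Y,Y'$ be Hadamard manifolds with curvature at most $-1$ whose curvature tensors are bounded together with all of their covariant derivatives. The conjugacy $h:SY\to SY'$ induced by any M\"obius homeomorphism $f:\partial Y\to\partial Y'$ is a bi-Lipschitz $C^\infty$ diffeomorphism which preserves the contact forms. In particular, $f\times f$ preserves the Liouville currents.
\end{theoremA}

We prove this for all uniformly continuous conjugacies between contact Anosov flows of bounded geometry (Theorem \ref{thm:flows}). Smoothness of conjugacies on closed contact $3$-manifolds is due to Feldman and Ornstein \cite{FO}. On closed manifolds of higher dimension, Hamenst\"adt \cite{Ham93} and Gogolev and Rodriguez Hertz \cite{GRH1,GRH2} obtained differentiability when the splittings are $C^1$, and smoothness under a pinching condition.

Neither theorem says that the metrics are isometric or nearly so. Moreover, the exponent in Theorem \ref{thm:A} is small, so Butt's estimate is sharper where it applies. The monotonicity conjecture of Croke, Dairbekov and Sharafutdinov (see \cite[Section 3.3]{CK}) would give a positive answer to the following.

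{\bf \noindent Question.} Can one take $\beta=1$ in Theorem \ref{thm:A} when $L=\infty$?

\subsection*{Organization of the paper}
Section \ref{sec:prelim} introduces adapted charts, the temporal function, and the orbit equivalences that we use. In Section \ref{sec:distortion} we show that matching lengths make the temporal functions nearly equal. We also prove there a contraction estimate for high derivatives along unstable leaves.

Section \ref{sec:proof} derives both theorems from a matching theorem. This theorem finds, near every point, one very small unstable disk on which the orbit equivalence is extremely close to a smooth map. The dynamics then enlarges the disk and restores uniform bounds.

The matching theorem is proved in Section \ref{sec:matching}. The use of the temporal function to produce functions matched by the conjugacy goes back to \cite{FO,Ham93,GRH1}, where its differentiability is essential. It need not be differentiable in our setting. However, it does depend smoothly on the Taylor coefficients of the \emph{leaves}. We differentiate in those coefficients, and we find the directions in which to do so by a semialgebraic Sard lemma in the spirit of Yomdin \cite{Yomdin}.

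\section{Preliminaries}\label{sec:prelim}

Throughout, $B_r$ is the closed ball of radius $r$ about the origin of a Euclidean space. Norms of functions and of their derivatives are supremum norms.

\subsection{Contact Anosov flows}
Let $N$ be a complete Riemannian manifold of dimension $2d+1$, with a contact form $\alpha$, Reeb field $X$ and Reeb flow $\varphi_t$. We call $\varphi_t$ a \emph{contact Anosov flow of bounded geometry} if:
\begin{itemize}
\item the injectivity radius and $|\alpha\wedge(d\alpha)^d|$ are bounded away from zero;
\item the curvature, $\alpha$ and $X$ are bounded, with all of their covariant derivatives;
\item there is an invariant splitting $\ker\alpha=E^s\oplus E^u$ such that $\|D\varphi_t|_{E^s}\|$ and $\|D\varphi_{-t}|_{E^u}\|$ are at most $Ce^{-\lambda t}$ for $t\ge0$, where $C,\lambda>0$.
\end{itemize}
The geodesic flow of a Hadamard manifold with pinched negative curvature and bounded derivatives of curvature is an example. We write $W^s$ and $W^u$ for the strong stable and unstable foliations, whose leaves are Legendrian. We write $\mu=|\alpha\wedge(d\alpha)^d|/d!$ for the Liouville measure. Objects attached to a second flow carry a prime.

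A constant is \emph{uniform} if it depends only on the bounds above and on the constants of the orbit equivalence introduced below. A family of maps is \emph{uniformly smooth} if its derivatives of each order have uniform bounds. The local theory of invariant manifolds \cite{KH,FH} uses only these bounds, and so it applies without compactness.

\begin{lemma}\label{lem:charts}
There are uniform $\eps_0>0$ and $\theta\in(0,1)$ such that every $p\in N$ is the origin of a chart $(x,y,t)\in\R^d\times\R^d\times\R$ of uniform size, uniformly smooth together with its inverse, with the following properties.
\begin{enumerate}[(a)]
\item We have $\alpha=dt-y\cdot dx$. Hence $X=\partial_t$ and $\mu$ is Lebesgue measure.
\item For uniformly small $\xi,\eta\in\R^d$, the local unstable manifold of $(0,\eta,0)$ and the local stable manifold of $(\xi,0,0)$ are
\[ \{(x,\nabla U_\eta(x),U_\eta(x))\}\quad\text{and}\quad\{(\nabla S_\xi(y),\,y,\,y\cdot\nabla S_\xi(y)-S_\xi(y))\}.\]
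Here $U_\eta,S_\xi$ are smooth on $B_{\eps_0}$, $U_\eta(0)=S_\xi(0)=0$, $\nabla U_\eta(0)=\eta$, $\nabla S_\xi(0)=\xi$, and $U_0=S_0=0$.
\item For every $k$, we have $\|U_\eta\|_{C^k}\le C_k|\eta|^\theta$ and $\|S_\xi\|_{C^k}\le C_k|\xi|^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Darboux's theorem, proved by Moser's method, gives (a) with uniform bounds. We may arrange that $E^u(p)$ and $E^s(p)$ are the $x$- and $y$-axes. A Legendrian graph over either axis has the form in (b). Let $S$ describe the stable manifold of $p$. The change of coordinates
\[ (x,y,t)\mapsto(x-\nabla S(y),\,y,\,t-y\cdot\nabla S(y)+S(y))\]
preserves $\alpha$ and straightens this manifold. If $U$ now describes the unstable manifold of $p$, then $(x,y,t)\mapsto(x,y-\nabla U(x),t-U(x))$ straightens it and fixes the stable one. This proves (b).

Local leaves are uniformly smooth and depend H\"older continuously on the base point in the $C^0$ topology. Thus $\|U_\eta\|_{C^0}\le C|\eta|^{2\theta}$ for some $\theta$. The inequality $\|U\|_{C^k}\le C_k\|U\|_{C^0}^{1/2}\|U\|_{C^{2k}}^{1/2}$ gives (c) for $U_\eta$, and the same argument applies to $S_\xi$.
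\end{proof}

It is important that $\theta$ does not depend on $k$.

\subsection{The temporal function}
For small $\xi$ and $\eta$, the equations $x=\nabla S_\xi(y)$ and $y=\nabla U_\eta(x)$ have a unique small solution, which we denote by $[\xi,\eta]=(x,y)$. By local product structure, every point of a ball of uniform radius in the section $\{t=0\}$ has this form. The two leaves in Lemma \ref{lem:charts}(b) both meet the orbit through $[\xi,\eta]$. The difference of their $t$-coordinates there is the \emph{temporal function}
\begin{equation}\label{eq:Delta}
\Delta_p(\xi,\eta)=U_\eta(x)+S_\xi(y)-x\cdot y,\qquad (x,y)=[\xi,\eta].
\end{equation}
Observe that $[\xi,\eta]$ is the critical point of the right-hand side, viewed as a function of $(x,y)$. If $|\xi|,|\eta|\le\rho$, then Lemma \ref{lem:charts}(c) gives
\begin{equation}\label{eq:flat}
[\xi,\eta]=(\xi,\eta)+O(\rho^{1+\theta}),\qquad \Delta_p(\xi,\eta)=\xi\cdot\eta+O(\rho^{2+\theta}).
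\end{equation}
The chart $(y,x,x\cdot y-t)$ is adapted to the reversed flow and gives the same temporal function with its arguments exchanged. Every statement below about unstable leaves therefore has a stable counterpart.

\subsection{Orbit equivalences}
A homeomorphism $h:N\to N'$ is a \emph{controlled orbit equivalence} if
\[ h(\varphi_tp)=\varphi'_{\tau(p,t)}(h(p)),\qquad \tau(p,t)=\int_0^t a(\varphi_sp)\,ds,\]
where $K^{-1}\le a\le K$, and where $h$, $h^{-1}$ and $a$ are $\theta$-H\"older with constant $K$ on distances at most $1$. We decrease $\theta$ so that one exponent serves here and in Lemma \ref{lem:charts} for both flows.

Such a map sends local weak stable and weak unstable leaves to leaves of the same kind. Use the charts at $p$ and $h(p)$, and forget the $t$-coordinates. Then $h$ induces a bi-H\"older map $\bar h_p$ between neighborhoods of $0\in\R^{2d}$ of uniform size. If $H^u_p$ and $H^s_p$ denote its restrictions to the two axes, then
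\[ \bar h_p[\xi,\eta]=[H^u_p\xi,H^s_p\eta].\]
Let $H_{p,\eta}(x)$ be the first component of $\bar h_p(x,\nabla U_\eta(x))$, and let $q=(0,\eta,0)$. The maps $H_{p,\eta}$ and $H^u_q$ describe the same correspondence of unstable leaves in different coordinates. Hence, on a ball of uniform radius,
\begin{equation}\label{eq:change}
H^u_q=\kappa'\circ H_{p,\eta}\circ\kappa^{-1},\qquad |H_{p,\eta}(x)|\le C|x|^\theta,\qquad |H_{p,\eta}-H^u_p|\le C|\eta|^{\theta^2},
\end{equation}
where $\kappa$ and $\kappa'$ fix $0$ and are uniformly smooth, as are their inverses.

We say that $h$ has \emph{distortion at most $\delta$} if
\[ |\Delta'_{h(p)}(H^u_p\xi,H^s_p\eta)-\Delta_p(\xi,\eta)|\le\delta\]
for every $p$ and for all $\xi,\eta$ in a ball of uniform radius. When $a\equiv1$, the map $h$ preserves time and the strong foliations, so its distortion is zero.

Both of our geometric settings give controlled orbit equivalences. Part (a) of the next lemma is Gromov's construction \cite{Gromov}; compare \cite{Butt2}.

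\begin{lemma}\label{lem:OE}
\begin{enumerate}[(a)]
\item If $(M',g',F)$ is $\mathbf K$-bounded, there is an $F_*$-equivariant controlled orbit equivalence $S\widetilde M\to S\widetilde M'$ whose constants depend only on $g$ and $\mathbf K$.
\item The conjugacy in Theorem \ref{thm:B} is controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho_o$ be the visual metric based at $o$, let $b(\zeta,o,z)=\lim_{w\to\zeta}(d(o,w)-d(z,w))$, and let $v^\pm$ be the endpoints of the geodesic $\gamma_v$. We use two standard facts about pinched Hadamard manifolds (see \cite{PPS,BS}).

First, for $z$ within a fixed distance of $o$, the function $b(\zeta,o,z)$ is H\"older in $\zeta$. For vectors based within a fixed distance of $o$, the Hopf coordinates $v\mapsto(v^-,v^+,b(v^+,o,\gamma_v(0)))$ are bi-H\"older. Second, the boundary map $f$ of a quasi-isometry $F$ is bi-H\"older from $\varrho_o$ to $\varrho_{F(o)}$. In both facts the constants do not depend on $o$.

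For (a), lift $F$ and fix a large number $R$. Let $h(v)$ be tangent to the geodesic from $fv^-$ to $fv^+$, at the point $z$ where $\int_0^R b(fv^+,F\gamma_v(s),z)\,ds=0$. Differentiating along the flow gives
\[ a(v)=R^{-1}\,b(fv^+,F\gamma_v(0),F\gamma_v(R)).\]
By the Morse lemma, $z$ is within a bounded distance of $F\gamma_v(0)$, and $1/(2K_0)\le a\le K_0$ once $R$ is large. In Hopf coordinates at $o$ and $F(o)$, the maps $h$ and $a$ are compositions of H\"older maps. The inverse of $h$ is also H\"older, because $f^{-1}$ is H\"older and $a$ is bounded below.

For (b), we recall the following from \cite{Biswas}. For $o\in Y$ and $o'\in Y'$ there is a positive function $J=J_{o,o'}$ on $\partial Y$ such that
\[ \varrho_{o'}(f\zeta,f\zeta_1)^2=J(\zeta)J(\zeta_1)\varrho_o(\zeta,\zeta_1)^2.\]
It is $2(\max J)^2$-Lipschitz, and for each $o$ one can choose $o'$ so that $|\log J|\le\frac12\log2$. With this choice $f$ is uniformly bi-Lipschitz. In Hopf coordinates at $o$ and $o'$, the conjugacy is $(v^-,v^+,t)\mapsto(fv^-,fv^+,t-\log J(v^+))$. So $h$ is uniformly H\"older, and $h^{-1}$ is the conjugacy induced by $f^{-1}$.
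\end{proof}

\section{Temporal distortion and regularity}\label{sec:distortion}

Our first goal is to bound the distortion in terms of finitely many lengths. This is a finite Liv\v{s}ic argument. More refined theorems of this kind are in \cite{GoL,DDMO}, but we only need a crude version, which we prove directly.

\begin{proposition}\label{prop:livsic}
Let $h$ be given by Lemma \ref{lem:OE}(a). There are $C,C_1\ge1$ and $s_0>0$, depending only on $g$ and $\mathbf K$, with the following property. If $0<s<s_0$ and the metrics have $(s,C_1\log(1/s))$-matching lengths, then $h$ has distortion at most $Cs^\theta$, and
\[ \Big|\int_{SM}(a-1)\,d\mu\Big|\le Cs^\theta.\]
\end{proposition}

\begin{proof}
For an orbit segment $I$ in $SM$, write $\mathcal I(I)=\int_I(a-1)\,dt$. If $I$ is the closed orbit in the class $c$, then $\mathcal I(I)=\ell_{g'}(F_*c)-\ell_g(c)$.

Set $T=C_0\log(1/s)$. If $C_0$ is large, then the flow for time $T$ shrinks local stable leaves to diameter at most $s$, and the backward flow does the same to local unstable leaves. Also, any two balls of radius $s$ are joined by an orbit segment with length in $[1,T]$. Indeed, the first ball contains an unstable disk which reaches unit size in time $O(\log(1/s))$. The second contains a stable disk which does so in backward time. Transitivity connects two disks of unit size in bounded time.

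Take $C_1=4C_0$. Consider a closed pseudo-orbit of total length at least $1$, made of at most three segments of length at most $T$, with jumps at most $2s$. By the closing lemma \cite{FH}, it is shadowed by a closed orbit of length at most $4T$. The shadowing distance is $O(s)$ at the jumps and decays exponentially away from them. Since $a$ is H\"older, the sum of $\mathcal I$ over the segments is $O(sT+s^\theta)=O(s^\theta)$.

Fix $o\in SM$. For each $p$, choose segments $I_p$ from $B(o,s)$ to $B(p,s)$ and $J_p$ from $B(p,s)$ to $B(o,s)$, with lengths in $[1,T]$. Set $u(p)=\mathcal I(I_p)$, which is a bounded function. The loop $I_pJ_p$ gives $\mathcal I(J_p)=-u(p)+O(s^\theta)$. Now let $I$ be any segment of length at most $T$ from $B(p_1,s)$ to $B(p_2,s)$. The loop $I_{p_1}IJ_{p_2}$ gives
\begin{equation}\label{eq:cob}
\mathcal I(I)=u(p_2)-u(p_1)+O(s^\theta).
\end{equation}
Summing this over consecutive segments of unit length, we find
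\[ \Big|\int_0^j(a-1)(\varphi_tp)\,dt\Big|\le Cjs^\theta+2\sup|u|.\]
Integrating in $p$, dividing by $j$ and letting $j\to\infty$ proves the second claim.

For the first claim we lift everything to the universal cover. If $q$ is in the local strong stable or unstable leaf of $p$, then $h(q)$ lies in the image under $\varphi'_{\varsigma(p,q)}$ of the corresponding strong leaf of $h(p)$. In the two cases,
\[ \varsigma(p,q)=\int_0^\infty\big(a(\varphi_tp)-a(\varphi_tq)\big)dt\quad\text{and}\quad\varsigma(p,q)=\int_{-\infty}^0\big(a(\varphi_tq)-a(\varphi_tp)\big)dt.\]
Truncating at time $\pm T$ costs $O(s^\theta)$. So \eqref{eq:cob} gives $\varsigma(p,q)=u(q)-u(p)+O(s^\theta)$ in both cases.

In the chart at $p$, let $q=(0,\eta,0)$ and $w=(\xi,0,0)$. Let $z^u\in W^u(q)$ and $z^s\in W^s(w)$ lie over $[\xi,\eta]$, so that $z^u=\varphi_\Delta(z^s)$ with $\Delta=\Delta_p(\xi,\eta)$. Let $\Delta'$ be the corresponding value for the second flow. Computing the $t$-coordinate of $h(z^u)$ along the two sides of this quadrilateral gives
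\[ \Delta'+\varsigma(p,q)+\varsigma(q,z^u)=\tau(z^s,\Delta)+\varsigma(p,w)+\varsigma(w,z^s).\]
By \eqref{eq:cob}, $\tau(z^s,\Delta)=\Delta+u(z^u)-u(z^s)+O(s^\theta)$. All values of $u$ cancel, and so $\Delta'=\Delta+O(s^\theta)$.
\end{proof}

We return to a general controlled orbit equivalence and study how the dynamics acts on smooth approximations of $H^u_q$. Fix a large uniform time $T$. Let $\mathsf f_q$ be the map $\varphi_{-T}:W^u(\varphi_Tq)\to W^u(q)$, and let $\mathsf g_q$ be the map $\varphi'_{\tau(q,T)}:W^u(h(q))\to W^u(h(\varphi_Tq))$, both written in the $x$-coordinates. These maps fix $0$ and are uniformly smooth on a ball $B_{\eps_1}$ of uniform radius. On this ball,
\begin{equation}\label{eq:equiv}
\|D\mathsf f_q\|\le\tfrac12,\qquad\|D\mathsf g_q\|\le\Lambda,\qquad H^u_{\varphi_Tq}=\mathsf g_q\circ H^u_q\circ\mathsf f_q,
\end{equation}
for a uniform $\Lambda\ge2$. We also take $T$ so large that $\varphi_T$ contracts distances in local stable leaves by a factor of $2$.

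For derivatives of high order, the contraction of $\mathsf f_q$ beats the expansion of $\mathsf g_q$. This mechanism is familiar from de la Llave's bootstrap of regularity \cite{dlL}.

\begin{lemma}\label{lem:contract}
Suppose that $2^k\ge8\Lambda$. There is $\omega\in(0,\min\{1,\eps_1\})$ such that, for every $e\in(0,\eps_1]$, there is $C_*$ with
\[ \|D^k(\mathsf g_q\circ\Psi\circ\mathsf f_q)\|\le\tfrac12\|D^k\Psi\|+C_*\]
for all $q$ and all smooth $\Psi:B_e\to B_\omega$.
\end{lemma}

\begin{proof}
Put $\Phi=\Psi\circ\mathsf f_q$. By the chain rule, and by interpolation of the intermediate derivatives between $\|\Psi\|\le1$ and $\|D^k\Psi\|$,
\[ \|D^k\Phi\|\le2^{-k}\|D^k\Psi\|+C\sum_{1\le j<k}\|D^j\Psi\|\le2^{1-k}\|D^k\Psi\|+C(e).\]
Let $Z=\|D^k\Phi\|+e^{-k}\omega$. The Landau--Kolmogorov inequality on $B_e$ gives $\|D^j\Phi\|\le c_k\,\omega^{1-j/k}Z^{j/k}$ for $0\le j\le k$. By scaling, $c_k$ does not depend on $e$.

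In the Fa\`a di Bruno formula for $D^k(\mathsf g_q\circ\Phi)$, every term other than $D\mathsf g_q\cdot D^k\Phi$ contains $i\ge2$ derivatives of $\Phi$ whose orders add up to $k$. Such a term is therefore $O(\omega^{i-1}Z)$. Hence
\[ \|D^k(\mathsf g_q\circ\Phi)\|\le\Lambda\|D^k\Phi\|+c_k'\,\omega Z,\]
where $c_k'$ does not depend on $e$ or $\omega$. Choose $\omega$ with $c_k'\omega\le\Lambda$. The right-hand side is then at most $2^{2-k}\Lambda\|D^k\Psi\|+C_*$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

In this section, $h$ is a controlled orbit equivalence between contact Anosov flows of bounded geometry. We assume the following result, whose proof occupies Section \ref{sec:matching}.

\begin{theorem}[Matching theorem]\label{thm:matching}
Let $m\ge1$. There are $r_0>0$ and constants $C_j$, uniform apart from their dependence on $m$, with the following property. Suppose that $0<r<r_0$ and that $h$ has distortion at most $r^{m+1}$. Then for every $p\in N$ there are $q\in W^s_{loc}(p)$ and a smooth map $\Psi:B_r\to\R^d$ such that
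\[ \sup_{B_r}|H^u_q-\Psi|\le C_0r^m\qquad\text{and}\qquad\|D^j\Psi\|\le C_jr^{-j}\quad\text{for } j\ge1.\]
\end{theorem}

The disk $B_r$ is tiny, the bounds on $\Psi$ are poor, and we cannot choose $q$. All three defects disappear when we flow forward for a time of order $\log(1/r)$. The price is a fixed power of $r$ in the error, which we can afford because $m$ is arbitrary.

\begin{proposition}\label{prop:leaf}
For every sufficiently large $k$, there are uniform $e_k,\delta_k,C>0$ and $\beta\in(0,\frac12]$ with the following property. If $0<\delta<\delta_k$ and $h$ has distortion at most $\delta$, then for every $p$ there is a smooth $\Phi:B_{e_k}\to\R^d$ with
\[ \|\Phi\|_{C^k}\le C\qquad\text{and}\qquad\sup_{B_{e_k}}|H^u_p-\Phi|\le C\delta^\beta.\]
The same holds for $H^s_p$.
\end{proposition}

\begin{proof}
Let $2^k\ge8\Lambda$ and take $\omega$ from Lemma \ref{lem:contract}. Choose $e\le\min\{1,\eps_1\}$ so that $H^u_q(B_e)\subset B_{\omega/2}$ for all $q$. By the chain rule there is $b\ge1$, depending only on $k$ and the uniform bounds, with the following property: if $Q\ge1$ and $\|D^j\Psi\|\le Q^j$ for $1\le j\le k$, then $\mathsf g_q\circ\Psi\circ\mathsf f_q$ satisfies the same inequalities with $bQ$ in place of $Q$. Choose integers $\nu$ and $m$, in this order, with
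\[ \nu\ge k(2+\log_2b),\qquad m\ge1+(\nu+1)\log_2\Lambda.\]
Set $r=\delta^{1/(m+1)}$, $R=\lceil\log_2(1/r)\rceil$ and $n=(\nu+1)R$.

Apply Theorem \ref{thm:matching} at the point $\varphi_{-nT}(p)$ to get $q_0$ and $\Psi_0$. Let $q_i=\varphi_{iT}(q_0)$ and $r_i=\min\{e,2^ir\}$, and define
\[ \Psi_{i+1}=\mathsf g_{q_i}\circ\Psi_i\circ\mathsf f_{q_i}\quad\text{on } B_{r_{i+1}}.\]
By \eqref{eq:equiv} and induction on $i\le n$,
\[ \sup_{B_{r_i}}|H^u_{q_i}-\Psi_i|\le C_0\Lambda^ir^m\le C'r.\]
For small $\delta$ this is at most $\omega/2$. Hence each $\Psi_i$ takes values in $B_\omega$, and the next map is well defined.

After $R$ steps we have $r_R=e$. The map $\Psi_0$ satisfies the derivative inequalities above with $Q=C''/r$, and $C''\le 2^R$ when $\delta$ is small. Therefore
\[ \|D^k\Psi_R\|\le(b^RC''/r)^k\le2^{\nu R}.\]
We apply Lemma \ref{lem:contract} during the remaining $\nu R$ steps and obtain $\|D^k\Psi_n\|\le1+2C_*$. By interpolation, $\|\Psi_n\|_{C^k}$ is uniformly bounded.

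Finally, $q_n$ lies on the local stable leaf of $p$, at distance $O(2^{-n})=O(r)$ from $p$. So $q_n=(0,\eta,0)$ in the chart at $p$, with $|\eta|\le Cr$. By \eqref{eq:change}, the map $\Phi=(\kappa')^{-1}\circ\Psi_n\circ\kappa$ is within $Cr^{\theta^2}$ of $H^u_p$ on a ball of uniform radius. This proves the claim with $\beta=\theta^2/(m+1)$. Reversing time gives the statement for $H^s_p$.
\end{proof}

We first treat zero distortion. By Lemma \ref{lem:OE}(b), Theorem \ref{thm:B} is a special case of the following.

\begin{theorem}\label{thm:flows}
Let $h:N\to N'$ be a time-preserving conjugacy between contact Anosov flows of bounded geometry. If $h$ and $h^{-1}$ are uniformly continuous, then $h$ is a bi-Lipschitz $C^\infty$ diffeomorphism and $h^*\alpha'=\alpha$.
\end{theorem}

\begin{proof}
The map $h$ preserves the strong foliations. Two points at distance $\rho$ on a strong leaf stay close for a time at least $c\log(1/\rho)$ in the expanding direction. So do their images, which are therefore at distance $O(\rho^\theta)$ for some $\theta>0$. By local product structure $h$ is H\"older, and the same holds for $h^{-1}$. Thus $h$ is controlled, and its distortion is zero.

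Letting $\delta\to0$ in Proposition \ref{prop:leaf}, we see that $H^u_p$ and $H^s_p$ are uniform limits of maps bounded in $C^k$. Since $k$ and $p$ are arbitrary, $h$ is uniformly smooth along both strong foliations. Its leafwise derivatives are continuous, by interpolation and the continuity of $h$. Because $h$ commutes with the flows, it is also uniformly smooth along the weak unstable foliation.

Journ\'e's lemma states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth \cite{Journe}. Hence $h$ is smooth, and by symmetry so is $h^{-1}$. The derivative of $h$ is bounded on $E^s$, $E^u$ and $\R X$, so it is bounded, and the same holds for $h^{-1}$. Finally, $Dh$ maps $X$ to $X'$ and $E^s\oplus E^u$ to the corresponding bundle of the second flow. This gives $h^*\alpha'=\alpha$.
\end{proof}

When the distortion is positive, $h$ need not be absolutely continuous. However, it nearly preserves the transverse volume at a suitable scale. Fix one $k$ in Proposition \ref{prop:leaf}, together with its exponent $\beta$.

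\begin{proposition}\label{prop:volume}
Suppose that $h$ has distortion at most $\delta$, where $\delta>0$ is small, and put $\rho=\delta^{\beta/2}$. Let $\chi$ be a Lipschitz function supported in a small ball of uniform radius. Then
\[ \Big|\int_{N'}\chi\circ h^{-1}\,d\mu'-\int_N\chi\,a\,d\mu\Big|\le C\rho^\theta\|\chi\|_{\mathrm{Lip}}.\]
\end{proposition}

\begin{proof}
Fix $p$. By Proposition \ref{prop:leaf} and Taylor's formula, there are uniformly bounded matrices $A$ and $B$ with
\[ H^u_p\xi=A\xi+O(\rho^2),\qquad H^s_p\eta=B\eta+O(\rho^2)\qquad\text{for } |\xi|,|\eta|=O(\rho).\]
Using \eqref{eq:flat} for both flows, we get
\[ \bar h_p(x,y)=(Ax,By)+O(\rho^{1+\theta})\qquad\text{for } |x|,|y|=O(\rho).\]
Since $\delta\le\rho^4$, the distortion bound and \eqref{eq:flat} also give $A\xi\cdot B\eta=\xi\cdot\eta+O(\rho^{2+\theta})$. Therefore $A^{\mathsf T}B=I+O(\rho^\theta)$. In particular, $A\oplus B$ has a uniformly bounded inverse and its determinant is $1+O(\rho^\theta)$.

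Now fix a chart, centered at $p_0$, which contains the support of $\chi$. Divide the section $\{t=0\}$ into half-open cubes $Q$ of side $\rho$, and apply the previous paragraph at the center of each cube near the support. Flow holonomies between sections are uniformly smooth and preserve Lebesgue measure. Hence $\bar h_{p_0}$ is within $O(\rho^{1+\theta})$ on $Q$ of an affine map whose linear part is bounded, has bounded inverse, and has determinant $1+O(\rho^\theta)$ in absolute value.

It follows that $\bar h_{p_0}(Q)$ is contained in the affine image of the concentric cube of side $\rho(1+C\rho^\theta)$. By Brouwer's fixed point theorem, it contains the affine image of the concentric cube of side $\rho(1-C\rho^\theta)$. Thus the measure $\bar\nu(E)=\Leb(\bar h_{p_0}(E))$ satisfies
\[ \bar\nu(Q)=(1+O(\rho^\theta))\Leb(Q).\]
The function $\psi(z)=\int\chi(z,t)\,a(z,t)\,dt$ is $\theta$-H\"older. By Fubini's theorem in the two charts, the integrals in the statement are $\int\psi\,d\bar\nu$ and $\int\psi\,d\Leb$. Comparing them cube by cube finishes the proof.
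\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The manifolds have the same dimension $n$, and $F$ is onto. So $\vol(M')\le K_0^n\vol(M)$, and we may assume that $\eps+e^{-L}$ is small. We may also assume that it is positive, since the remaining case follows by taking a limit.

Let $h$ be given by Lemma \ref{lem:OE}(a), and put $s=\max\{\eps,e^{-L/C_1}\}$. By Proposition \ref{prop:livsic}, $h$ has distortion at most $\delta=Cs^\theta$. The map $h$ descends to a homeomorphism $SM\to SM'$. Choose a finite Lipschitz partition of unity on $SM$ with small supports, and apply Proposition \ref{prop:volume} to a lift of each of its members. Adding the results, we get
\[ \mu'(SM')=\int_{SM}a\,d\mu+O(\delta^{\beta\theta/2})=\mu(SM)+O(\delta^{\beta\theta/2}),\]
where the last step is again Proposition \ref{prop:livsic}. The Liouville volume is $\vol(S^{n-1})$ times the Riemannian volume, and $s\le(\eps+e^{-L})^{1/C_1}$. The theorem follows after renaming the exponent.
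\end{proof}

\section{Semialgebraic sets and matching functions}\label{sec:matching}

It remains to prove Theorem \ref{thm:matching}. The Taylor coefficients of pairs of corresponding unstable leaves form a set which is only H\"older, so it has no tangent vectors of its own. We will see that it nearly satisfies many polynomial equations of bounded degree. The next lemma supplies vectors which are nearly tangent to all of these equations.

\subsection{A Sard lemma}
We use three standard facts about semialgebraic families \cite{vdD}.
\begin{itemize}
\item A semialgebraic family of surjections has a semialgebraic family of sections.
\item A semialgebraic map is $C^1$ outside a set of lower dimension.
\item For a semialgebraic family of functions of one variable, there is a single bound on the number of points and intervals into which the domain must be cut to make each function continuous and monotone on each piece.
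\end{itemize}

\begin{lemma}\label{lem:sard}
Let $\pi:\R^l\to\R^d$ be a coordinate projection, and let $\mathcal F$ be a bounded family of polynomials on $\R^l$ of degree at most $D$. Let $\mathcal A\subset[-1,1]^l$ be any set such that $\pi(\mathcal A)\supset[0,\rho]^d$ and $|G|\le E$ on $\mathcal A$ for all $G\in\mathcal F$, where $\rho,E>0$. Then there are $z\in\mathcal A$ and $v_1,\dots,v_d\in\R^l$ such that $\pi(v_i)$ is the $i$-th standard basis vector,
\[ |v_i|\le C/\rho,\qquad\text{and}\qquad|d_zG(v_i)|\le CE/\rho\quad\text{for all } G\in\mathcal F.\]
The constant $C$ depends only on $l$ and $D$.
\end{lemma}

\begin{proof}
Choose a basis $G_1,\dots,G_J\in\mathcal F$ of the span of $\mathcal F$ whose determinant, in absolute value, is at least half of the supremum over all such bases. By Cramer's rule, every member of $\mathcal F$ is a combination of the $G_j$ with coefficients at most $2$ in absolute value. Since $J$ is bounded in terms of $l$ and $D$, it suffices to treat the $G_j$.

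Given $\Theta>0$, call $z$ \emph{good} if there are vectors $v_i$ projecting to the standard basis with $|v_i|\le\Theta/\rho$ and $|d_zG_j(v_i)|\le\Theta E/\rho$ for all $i,j$. Let $\mathcal Z$ be the set of $z\in[-1,1]^l$ which are not good and which satisfy $|G_j(z)|\le E$ for all $j$. The sets $\mathcal Z$ form one semialgebraic family, whose parameters are $\rho$, $E$, $\Theta$ and the coefficients of the $G_j$.

Suppose that no point of $\mathcal A$ is good. Then $\mathcal A\subset\mathcal Z$, so $\pi(\mathcal Z)\supset[0,\rho]^d$. Choose a section $\sigma:[0,\rho]^d\to\mathcal Z$ of $\pi$ which depends semialgebraically on all of the parameters. On each line parallel to an axis, each coordinate $\sigma_\iota$ and each function $G_j\circ\sigma$ has at most $b$ monotone pieces. Here $b$ depends only on $l$ and $D$; in particular, it does not depend on $\Theta$. Since $|\sigma_\iota|\le1$ and $|G_j\circ\sigma|\le E$, integration along these lines gives
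\[ \int_{[0,\rho]^d}|\partial_i\sigma_\iota|\le2b\rho^{d-1},\qquad\int_{[0,\rho]^d}|\partial_i(G_j\circ\sigma)|\le2bE\rho^{d-1}.\]
Hence there is a point $w$ at which $\sigma$ is differentiable and
\[ \sum_{i,\iota}|\partial_i\sigma_\iota(w)|+E^{-1}\sum_{i,j}|\partial_i(G_j\circ\sigma)(w)|\le2bd(l+J)/\rho.\]
If $\Theta=2bd(l+J)$, then the vectors $v_i=\partial_i\sigma(w)$ show that $\sigma(w)$ is good. This contradicts $\sigma(w)\in\mathcal Z$.
\end{proof}

\subsection{Matching theorem}
Fix $m$ and $p$, and work in the charts at $p$ and $h(p)$. Set
\[ \rho=r^{\theta/3},\qquad\sigma=\rho^{\theta^2/2},\]
and fix an integer $D\ge6(m+1)/\theta^3$, so that $\sigma^D\le r^{m+1}$. From now on constants may depend on $D$, and $r$ is small. We write $\xi'=H^u_p\xi$ and $\eta'=H^s_p\eta$, and we restrict attention to
\[ |\xi|\le\rho^{\theta/2}\qquad\text{and}\qquad\eta'\in[0,\rho]^d.\]
Then $|\eta|\le C\rho^\theta$, and all of $\xi,\xi',\eta,\eta'$ are $O(\sigma)$.

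\emph{Step 1: the temporal function as a function of the leaf.}
For a coefficient vector $c=(c_\gamma)_{1\le|\gamma|\le D}$, let $V_c(x)=\sum c_\gamma x^\gamma$. If $c$ is small, the function
\[ (x,y)\mapsto V_c(x)+S_\xi(y)-x\cdot y\]
has a unique small critical point, and this point is non-degenerate. Write $x(c,\xi)$ for its first component and $\mathcal D(c,\xi)$ for the critical value. By the implicit function theorem, $\mathcal D$ is smooth in $c$, with bounds independent of $\xi$ and $p$. Since we are at a critical point, its derivative in the direction $\dot c$ is
\begin{equation}\label{eq:envelope}
\partial_c\mathcal D(c,\xi)\,\dot c=V_{\dot c}(x(c,\xi)).
\end{equation}
This is where the contact structure is used: the stable leaf enters the right-hand side only through the point $x(c,\xi)$.

Let $c(\eta)$ be the Taylor coefficients of $U_\eta$ at $0$, up to order $D$. By Lemma \ref{lem:charts}(c), we have $|c(\eta)|=O(\sigma)$. The critical points for $U_\eta$ and for $V_{c(\eta)}$ both lie in a ball of radius $O(\sigma)$, and on this ball the two functions differ by $O(\sigma^D)$ in the $C^1$ norm. Let $x(\xi,\eta)$ denote the first component of $[\xi,\eta]$. By \eqref{eq:Delta},
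\begin{equation}\label{eq:trunc}
\mathcal D(c(\eta),\xi)=\Delta_p(\xi,\eta)+O(\sigma^D),\qquad x(c(\eta),\xi)=x(\xi,\eta)+O(\sigma^D).
\end{equation}
The same holds for the second flow, with objects $\mathcal D'$, $c'(\eta')$ and $x'(\xi',\eta')$.

\emph{Step 2: matched polynomials.}
Let $G_\xi(c,c')$ be the Taylor polynomial of degree $D$, at $(0,0)$, of
\[ (c,c')\mapsto\mathcal D(c,\xi)-\mathcal D'(c',\xi').\]
These polynomials form a bounded family. Let
\[ \mathcal A=\{(c(\eta),c'(\eta')):\eta'\in[0,\rho]^d\}.\]
The points of $\mathcal A$ have size $O(\sigma)$, so the Taylor remainder and its gradient are $O(\sigma^D)$ on $\mathcal A$. By \eqref{eq:trunc} and the bound on the distortion, we have $|G_\xi|\le Cr^{m+1}$ on $\mathcal A$.

The linear coefficients of $c'(\eta')$ are exactly $\eta'$. Thus, if $\pi$ is the projection to the linear coefficients of $c'$, then $\pi(\mathcal A)=[0,\rho]^d$. Lemma \ref{lem:sard} now gives a point $(c(\eta),c'(\eta'))\in\mathcal A$ and vectors $v_i=(\dot c_i,\dot c_i')$. We fix this $\eta$ and define
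\[ P=(V_{\dot c_1},\dots,V_{\dot c_d}),\qquad P'=(V_{\dot c_1'},\dots,V_{\dot c_d'}).\]
These polynomial maps fix $0$, their coefficients are $O(1/\rho)$, and $DP'(0)=I$. Combining the bound on $dG_\xi(v_i)$ with \eqref{eq:envelope} and \eqref{eq:trunc}, we obtain
\[ |P(x(\xi,\eta))-P'(x'(\xi',\eta'))|\le Cr^{m+1}/\rho\le Cr^m\qquad\text{whenever } |\xi|\le\rho^{\theta/2}.\]

Let $|x|=O(r)$. The point $(x,\nabla U_\eta(x))$ has size $O(\rho^\theta)$. By \eqref{eq:flat} it equals $[\xi,\eta]$ for some $\xi$ with $|\xi|=O(\rho^\theta)$, so $|\xi|\le\rho^{\theta/2}$. For this $\xi$ we have $x'(\xi',\eta')=H_{p,\eta}(x)$. We have proved the approximate matching relation
\begin{equation}\label{eq:match}
|P(x)-P'(H_{p,\eta}(x))|\le Cr^m\qquad\text{for } |x|=O(r).
\end{equation}

\emph{Step 3: inversion.}
The map $w\mapsto\rho^{-1}P'(\rho w)$ has derivative $I$ at $0$ and bounded higher derivatives on the unit ball. Hence $P'$ is injective on a ball $B_{c_1\rho}$. It has an inverse defined on a ball $B_{c_2\rho}$, which is $2$-Lipschitz and whose $j$-th derivative is $O(\rho^{1-j})$.

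For $|x|=O(r)$, we have $P(x)=O(r/\rho)=O(\rho^2)$. By \eqref{eq:change}, we also have $H_{p,\eta}(x)=O(r^\theta)=O(\rho^3)$. So we may apply the inverse of $P'$ in \eqref{eq:match}. The map $\Psi_1=(P')^{-1}\circ P$ then satisfies
\[ |H_{p,\eta}(x)-\Psi_1(x)|\le Cr^m,\qquad\|D^j\Psi_1\|\le C_j\rho^{-2j}\le C_jr^{-j}.\]
Finally, let $q=(0,\eta,0)\in W^s_{loc}(p)$ and $\Psi=\kappa'\circ\Psi_1\circ\kappa^{-1}$, with $\kappa$ and $\kappa'$ as in \eqref{eq:change}. This map has the properties required in Theorem \ref{thm:matching}, which completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}. \qed

\end{document}
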